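\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{\textbf{Remarks}}
\def\RR{\mathbb R}
\def\M{\mathcal M}
\def\la{\lambda}
\def\ve{\varepsilon}
\def\qf{\mathfrak q}

\begin{document}

\title{\textbf{Nearly sharp $L^p$-estimates for maximal averages along arbitrary smooth hypersurfaces in $\RR^d$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} We study the maximal operator $\M$ associated to a smooth, non-negative, compactly supported density $\mu$ on an arbitrary smooth hypersurface in $\RR^d$. A conjecture of Stein, Iosevich and Sawyer predicts that $\M$ is $L^p$-bounded for $p>h$ whenever $|\widehat\mu(\xi)|\le C|\xi|^{-1/h}$ with $h\ge2$.

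Our main result gives boundedness for $p>h+e(h)$ in every dimension, where $e(h)=\min\{\frac{h-2}{2h-1},\frac1{h-2}\}$. The error $e(h)$ does not depend on $d$, is at most $1/3$, and tends to zero as $h\to2$ and as $h\to\infty$. For every transversal smooth hypersurface with critical exponent $p_c>2$, testing on slabs therefore determines $p_c$ up to this error. The conjecture itself remains open.

For large $h$ we decouple in one variable at a time, and show that a loss in this process forces the piece of the surface under consideration to have very small measure.

\tableofcontents

\section{Introduction}
\subsection{Preliminaries}

Let $S$ be a smooth hypersurface in $\RR^d$, $d\ge2$, and let $d\mu=\rho\,dS$ with $0\le\rho\in C_0^\infty(S)$. We consider
\[
A_tf(y):=\int f(y-tz)\,d\mu(z),\qquad \M f(y):=\sup_{t>0}|A_tf(y)|.
\]
The basic problem is to find the infimum $p_c$ of the exponents $p$ for which $\M$ is bounded on $L^p(\RR^d)$. For the sphere, $p_c=d/(d-1)$ by Stein \cite{St76} and Bourgain \cite{Bo86}. Plane curves of finite type were treated by Iosevich \cite{Io94}.

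Much is known in $\RR^3$. Call $S$ {\it transversal} at a point if its affine tangent plane there misses the origin. For transversal surfaces of finite type, Ikromov--Kempe--M\"uller \cite{IKM10} identified $p_c$ with Varchenko's height when the latter is at least two. Smaller heights are studied in \cite{BDIM19,BIM25}. Buschenhenke--Li--M\"uller--Wang \cite{BLMW} recently found $p_c$ for mixed homogeneous surfaces through the origin, where transversality fails. These works depend on the fine structure of singularities in two variables.

For general $d$ there are two guiding conjectures. The first is due to Stein for $h=2$ and to Iosevich--Sawyer \cite{IS97} for $h>2$. It asserts that the decay estimate
\begin{equation}\label{decay}
|\widehat\mu(\xi)|\le C|\xi|^{-1/h},\qquad h\ge2,
\end{equation}
implies $p_c\le h$. The second, due to Buschenhenke--Ikromov--M\"uller \cite{BIM25}, asserts that in the transversal case $p_c$ can be found by testing $\M$ on symmetric convex bodies.

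Oh \cite{Oh} proved the first conjecture for $h=2$. For $h>2$ and $d\ge4$, sharp results have been obtained for convex hypersurfaces of finite line type \cite{IS97}, under conditions on the Newton polyhedron \cite{Gr12}, and for classes of hypersurfaces in $\RR^4$ with vanishing Gaussian curvature \cite{IT}. For analytic hypersurfaces, Greenblatt \cite{Gr21} derived smoothing estimates from an integrability condition related to \eqref{decay}, and Lee--Lee--Oh--Oh \cite{LLOO} showed that only transversal points matter when $p>2$. The general theorems of Sogge--Stein \cite{SS85} and Oh \cite{Oh} show that $p_c<\infty$. Their bounds depend on orders of vanishing, which in high dimension may be much larger than $h$.

\subsection{The main result}

We shall use \eqref{decay} only through the {\it slab condition}
\begin{equation}\label{slab}
\mu(\{z:|z\cdot\omega-c|\le\delta\})\le C\delta^{1/h}\qquad(|\omega|=1,\ c\in\RR,\ \delta>0).
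\end{equation}
This follows from \eqref{decay}. Indeed, majorizing $\mathbf 1_{[-1,1]}$ by a Schwartz function with spectrum in $[-1,1]$, we can bound the left-hand side by $C\delta\int_{|s|\le1/\delta}|\widehat\mu(s\omega)|\,ds$. Put
\[
e(h):=\frac{h-2}{2h-1}\quad\text{for }2\le h\le5,\qquad e(h):=\frac1{h-2}\quad\text{for }h\ge5.
\]
This function is continuous, and $0\le e(h)\le e(5)=1/3$.

\begin{theorem}\label{main}
Let $S$ be any smooth hypersurface in $\RR^d$, and assume that $\mu$ satisfies \eqref{decay}, or just \eqref{slab}, with some $h\ge2$. Then $\M$ is bounded on $L^p(\RR^d)$ for every
\[
p>h+e(h).
\]
If $h\ge2d$, then $\M$ is bounded for every $p>h$.
\end{theorem}

Let $h_\mu$ be the infimum of all $h\ge1$ for which \eqref{slab} holds. Together with the necessary condition in Section \ref{secnec}, the theorem yields

\begin{corollary}\label{cor}
Assume that $S$ is transversal on the support of $\mu$, and that $p_c>2$ or $h_\mu\ge2$. Then $h_\mu\ge2$, and
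\[
h_\mu\le p_c\le h_\mu+e(h_\mu).
\]
\end{corollary}

\begin{remarks}
(a) We do not know whether $e(h)$ can be replaced by $0$ in general, so neither conjecture is settled here. What we prove is that in the range $p>2$ their predictions are correct up to $e(h)$, in all dimensions.

(b) If $S$ is analytic, small neighborhoods of non-transversal points contribute operators which are bounded for all $p>2$, by \cite{LLOO}. After these are removed by a partition of unity, the corollary applies to what is left. It thus locates $p_c$ for every analytic hypersurface with $p_c>2$.
\end{remarks}

In Section \ref{secred} we reduce the theorem to a uniform estimate for semialgebraic pieces of polynomial graphs. For small $h$ this estimate follows by interpolation between $L^2$ and $L^\infty$ (Section \ref{secsmall}). There we decompose according to the sizes of derivatives, as in \cite{Oh,LLOO}.

For large $h$ we integrate over one coordinate at a time (Section \ref{seclarge}). Each step is a vector-valued version of the decoupling method for curves developed in \cite{PS07,BGHS,KLO}. In the $q$-th power of the $L^q$-norm, the $i$-th step loses a factor $L_i$. The key observation is that a piece $V$ of the surface on which these losses occur satisfies
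\[
|V|\lesssim(L_1\cdots L_{d-1})^{-(q-2)}.
\]
The total loss is therefore at most a constant times $|V|^{-1/(q-2)}$, however many steps there are.

\subsection{An example}

Let $d=2k+1$ and let $S$ be the graph of $1+\phi$, where
\[
\phi(x)=\sum_{j=1}^k\big((x_{2j}-x_{2j-1}^2)^a+x_{2j-1}^b\big),\qquad \frac1h:=\frac ka+\frac kb\le\frac12 .
\]
Assume that $\rho$ is positive at $x=0$ and has small support. Each summand has height $kh$. By \cite{IM11}, product densities satisfy \eqref{decay} with any number larger than $h$ in place of $h$. Since $\rho$ is dominated by such a density, $h_\mu\le h$. Horizontal slabs show that $h_\mu\ge h$.

For $k=10$, $a=200$, $b=600$ we obtain a non-convex hypersurface in $\RR^{21}$ which has contact of order $200$ with its tangent plane. Corollary \ref{cor} gives $15\le p_c\le15+\frac1{13}$.

\medskip
\textbf{Conventions}: We put $n:=d-1$. The letter $\la$ denotes a large dyadic number, $\ve>0$ is small, and $\Lambda$ is an affine function on $\RR^n$. The constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on the dimension, the exponents, $\ve$, fixed smooth functions and bounds for degrees, but never on $\la$. The spectrum of a function is the support of its Fourier transform. We write $|D^j\phi|:=\max_{|\alpha|=j}|\partial^\alpha\phi|$. We shall often use that a fixed bump function composed with any affine map is an $L^q$-multiplier of norm $O(1)$.

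\section{Basic properties of semialgebraic sets and families of norms}

\subsection{Semialgebraic sets}

We call a set or a function {\it tame} if it is semialgebraic and can be described by $O(1)$ polynomials of degree $O(1)$. There is no restriction on their coefficients. We use the following standard facts (see \cite{BCR,YC}).
\begin{itemize}
\item[(T1)] A first order formula of bounded length in tame data defines a tame set. From the non-empty fibers of a tame set one can select points in a tame way.
\item[(T2)] A tame subset of $[0,1]^n$ has $O(1)$ connected components. Any two points of a component are joined within it by a path of length $O(1)$.
\item[(T3)] Let $g$ be a tame function of one variable and $k=O(1)$. After removing $O(1)$ points, its domain consists of $O(1)$ open intervals on which $g$ is $C^k$ and $g,g',\dots,g^{(k)}$ are monotone.
\end{itemize}
If $|g|\lesssim1$ in (T3), then the mean value theorem and induction on $k$ show that, on each of these intervals $I$,
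\begin{equation}\label{deriv}
|g^{(k)}(u)|\lesssim\operatorname{dist}(u,\partial I)^{-k}.
\end{equation}
The next lemma is a simple case of the quantitative Sard argument of \cite{YC}.

\begin{lemma}\label{sard}
Let $\phi$ be a polynomial of degree $O(1)$ and $\sigma>0$. Then $\{x\in[0,1]^n:|D^2\phi(x)|\le\sigma\}$ is covered by $O(1)$ sets of the form $\{|\phi-\Lambda|+|\nabla(\phi-\Lambda)|\le C\sigma\}$.
\end{lemma}

\begin{proof}
On each component let $\Lambda$ be the first order Taylor polynomial of $\phi$ at one of its points, and integrate twice along the paths in (T2).
\end{proof}

\subsection{Regular families of norms}

Let $\|\cdot\|_u$, $u\in I$, be norms on $\RR^{d+1}$ indexed by a bounded interval, with
\begin{equation}\label{normbd}
\la^{-1}|\zeta|\le\|\zeta\|_u\lesssim|\zeta|.
\end{equation}
For an interval $J\subset I$ put $\|\zeta\|_J:=\sup_{u\in J}\|\zeta\|_u$. We call the family {\it polynomial} if $\|\zeta\|_u\sim|M(u)\zeta|$ for a square matrix $M(u)$ whose entries are polynomials of degree $O(1)$. In this case we set
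\[
\qf_{u,\ell}(\zeta):=\sum_{k\ge0}\ell^{2k}|M^{(k)}(u)\zeta|^2,\qquad\ell>0.
\]
All norms on the polynomials of bounded degree are equivalent. Hence
\begin{equation}\label{qf}
\|\zeta\|_J^2\sim\qf_{u,|J|}(\zeta)\quad(u\in J),\qquad \qf_{u,\ell}\sim\qf_{u',\ell}\quad(|u-u'|\le\ell).
\end{equation}
In particular, $\|\cdot\|_J\sim\|\cdot\|_I$ if $|J|\sim|I|$. We call a polynomial family {\it regular} if
\[
\det\qf_{u,\ell}\sim\det\qf_{u',\ell}\qquad\text{for all }u,u'\in I,\ \ell>0.
\]

\begin{lemma}\label{partition}
Let $E\subset\RR^i\times[0,1]$ be tame, and let $\|\cdot\|_{a,u}$, $(a,u)\in E$, be a tame family of norms satisfying \eqref{normbd}. Then $E$ is the disjoint union of $O(\la^{2\ve})$ tame sets $E^\nu$ and a remainder, such that for every $a\in\RR^i$:
\begin{itemize}
\item[(a)] each fiber $\{u:(a,u)\in E^\nu\}$ is either empty or an interval of length at least $\la^{-2}$ on which the family $u\mapsto\|\cdot\|_{a,u}$ is regular;
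\item[(b)] the fiber of the remainder has measure $O(\la^{-1})$.
\end{itemize}
\end{lemma}

\begin{proof}
By the Whitney pieces of an interval $(b,b+s)$ we mean the intervals $[b+2^{-j-1}s,b+2^{-j}s)$, $j\ge1$, and their mirror images. We always discard those shorter than $\la^{-2}$.

By John's theorem and (T1), $\|\zeta\|_{a,u}\sim|\tilde M(a,u)\zeta|$ for a tame matrix $\tilde M$ with bounded entries. Fix $a$ and apply (T3) to these entries with $k:=\lceil2/\ve\rceil$. Cut each Whitney piece of the resulting intervals into $\lceil\la^\ve\rceil$ equal parts. By \eqref{deriv}, on each part $\tilde M$ differs by $O(\la^{-2})$ from its Taylor polynomial $M$ of degree $k-1$ at the midpoint. In view of \eqref{normbd}, the family is polynomial on this part.

By the Cauchy--Binet formula, $\det\qf_{u,\ell}=\sum_jw_j(u)\ell^{2j}$, where the $w_j\ge0$ are polynomials of degree $O(1)$. Cut the part at the real parts of the complex roots of all $w_j\not\equiv0$, and pass again to Whitney pieces. On such a piece each $w_j$ varies only by a bounded factor, so the family is regular.

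We have obtained $O(\la^\ve\log^2\la)$ intervals and discarded a set of measure $O(\la^{\ve-2}\log\la)$. Label each interval by the tuple $\nu$ of its ordinal numbers in the successive subdivisions. For fixed $\nu$, its endpoints are tame functions of $a$ by (T1).
\end{proof}

\subsection{A volume inequality}

For $q\ge2$ we define the {\it loss} of a family of norms on $I$ by
\[
L_q(I):=\sup_{J\subset I}\ \sup_{\zeta\ne0}\Big(\frac{|J|}{|I|}\Big)^{q/2}\frac{\|\zeta\|_I}{\|\zeta\|_J}.
\]
By \eqref{normbd}, $1\le L_q(I)\lesssim\la$. Fix a linear hyperplane $X\subset\RR^{d+1}$, and let $\Delta_J$ be the reciprocal of the $d$-dimensional volume of $\{\zeta\in X:\|\zeta\|_J\le1\}$.

\begin{lemma}\label{volume}
Assume that the family is regular on $I$.
\begin{itemize}
\item[(a)] If $q\ge2d$, then $L_q(I)\lesssim1$.
\item[(b)] If $q\ge5$, there is an interval $J\subset I$ such that
\[
\frac{\Delta_I}{|I|}\gtrsim L_q(I)^{q-2}\,\frac{\Delta_J}{|J|}.
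\]
\end{itemize}
\end{lemma}

The main step, inequality \eqref{gap} below, is a quantitative form of a classical fact: the orders of vanishing of a linear system at a general point of a curve have no gaps.

\begin{proof}
Write $L:=L_q(I)$. After an affine change of $u$ and a linear change of $\zeta$, we may assume that $I$ has endpoints $0$ and $1$, and that $\|\zeta\|_I\sim|\zeta|$. Let $\ell$ be the length of an interval on which the supremum defining $L$ is attained up to a factor $2$. If $\ell\ge1/2$, then $L\lesssim1$ and we take $J=I$. So let $\ell<1/2$, and define $\alpha\ge q/2$ by
\[
L=\ell^{q/2-\alpha}.
\]

Let $s_1(u)^2\le\dots\le s_{d+1}(u)^2$ be the eigenvalues of $\qf_{u,\ell}$. Their elementary symmetric functions $E_j(u)$ are polynomials in $u$ of degree $O(1)$, and $E_j(u)$ is comparable to the product of the $j$ largest eigenvalues. Choose an interval $I'\subset(0,1/2)$ of length $\sim1$ at distance $\gtrsim1$ from all complex roots of the $E_j$. Then $E_j\sim\sup_IE_j$ on $I'$ for every $j$. Hence $s_j(u)\sim s_j$ on $I'$, with numbers $s_j$ independent of $u$. Moreover $s_{d+1}\sim1$, since $\sup_IE_1\sim1$.

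By regularity, $E_{d+1}$ is comparable to a constant on all of $I$. Therefore $s_1(u)^2\sim E_{d+1}(u)/E_d(u)\gtrsim s_1^2$ for every $u\in I$. By \eqref{qf} and the choice of $\ell$, this gives
\begin{equation}\label{s1}
s_1\lesssim\ell^\alpha.
\end{equation}
We claim that
\begin{equation}\label{gap}
s_{j+1}\lesssim s_j/\ell,\qquad j=1,\dots,d.
\end{equation}
Let $\Pi_u$ be the orthogonal projection onto the span of the first $j$ eigenvectors of $\qf_{u,\ell}$. Suppose that $u,u'\in I'$, $|u-u'|\le\ell$, and that $\zeta=\Pi_u\zeta$ has length at most one. Then $\qf_{u',\ell}(\zeta)\sim\qf_{u,\ell}(\zeta)\lesssim s_j^2$, so that
\[
|\zeta-\Pi_{u'}\zeta|\lesssim s_j/s_{j+1}.
\]
Fix $u_0\in I'$ and a unit vector $\zeta_0=\Pi_{u_0}\zeta_0$. Any $u\in I'$ can be reached from $u_0$ in $O(1/\ell)$ steps of length at most $\ell$. Projecting at each step, we see that $\zeta_0$ is within $O(s_j/(\ell s_{j+1}))$ of a vector of length at most one in the range of $\Pi_u$. Thus
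\[
1\sim\|\zeta_0\|_{I'}\lesssim s_j+\frac{s_j}{\ell s_{j+1}}\lesssim\frac{s_j}{\ell s_{j+1}},
\]
which proves \eqref{gap}.

From \eqref{s1} and \eqref{gap} we get $s_{j+1}\lesssim\ell^{(\alpha-j)_+}$. For $j=d$ this says that $\ell^{(\alpha-d)_+}\gtrsim1$, and (a) follows. It also follows that the infinite product $\prod_{j>d}\ell^{(\alpha-j)_+}$ has $O(1)$ factors different from $1$, each of size $\sim1$.

Now let $J:=[u,u+\ell]$ with $u\in I'$. By Cauchy's interlacing theorem, the $j$-th eigenvalue of the restriction of $\qf_{u,\ell}$ to $X$ is at most $s_{j+1}(u)^2$. Hence
\[
\frac{\Delta_J}{\Delta_I}\lesssim s_2\cdots s_{d+1}\lesssim\ell^{\sum_{j\ge1}(\alpha-j)_+}\le\ell^{\alpha(\alpha-1)/2}.
\]
In the last step we used that the sum is the piecewise linear interpolant, at the integers, of the convex function $\alpha(\alpha-1)/2$. Finally, for $q\ge5$,
\[
\frac{\alpha(\alpha-1)}2-1-(q-2)\Big(\alpha-\frac q2\Big)=\frac12\Big[\Big(\alpha-q+\frac32\Big)^2+q-\frac{17}4\Big]\ge0.
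\]
Thus $\Delta_J/\Delta_I\lesssim\ell L^{2-q}$, which is (b).
\end{proof}

\section{Necessary conditions}\label{secnec}

The following slab test is well known (compare \cite{IS97,LLOO}).

\begin{proposition}\label{nec}
If $S$ is transversal on the support of $\mu$ and $\M$ is bounded on $L^p$, $1\le p<\infty$, then \eqref{slab} holds with $h=p$.
\end{proposition}

\begin{proof}
By transversality and compactness there is $c_0>0$ such that, for all unit vectors $\omega$, the tangential gradient of $z\mapsto z\cdot\omega$ has length $\gtrsim1$ at all points of the support with $|z\cdot\omega|\le2c_0$. We may assume that $\delta\le c_0$ and $|c|\lesssim1$. If $|c|\le c_0$, the slab has measure $O(\delta)$.

If $|c|\ge c_0$, let $f$ be the characteristic function of $\{|y\cdot\omega|\le2\delta,\ |y|\le C\}$ with $C$ large. The points $y=tc\,\omega+y'$ with $1\le t\le2$, $y'\perp\omega$ and $|y'|\le1$ form a set of measure $\gtrsim1$. At each of them $A_tf(y)\ge\mu(\{|z\cdot\omega-c|\le\delta\})$. Since $\|f\|_p\lesssim\delta^{1/p}$, the claim follows.
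\end{proof}

Thus $p_c\ge h_\mu$. If $h_\mu\le2$, then Theorem \ref{main} gives $p_c\le2$. If $h_\mu\ge2$, we let $h\downarrow h_\mu$ in that theorem. This proves Corollary \ref{cor}.

\section{Sufficiency of the assumptions in Theorem \ref{main}: Reduction to polynomial graphs}\label{secred}

\subsection{A uniform estimate}

Let $\beta\in C_0^\infty(\RR^d)$ be supported where $\xi_d\ne0$, and put $f_\la:=\beta(D/\la)f$. For a polynomial $\phi$ and $W\subset[0,1]^n$ let
\[
T_Wf(y,t):=\int_Wf_\la\big(y-t(x,\phi(x))\big)\,dx.
\]
We write $\|T_W\|_q$ for the norm of this operator from $L^q(\RR^d)$ to $L^q(\RR^d\times[\frac12,4])$.

\begin{theorem}\label{uniform}
Let $\phi$ and $\varrho$ be real polynomials of degree $O(1)$, where $\phi$ has coefficients of size $O(1)$. Let $W\subset[0,1]^n$ be a tame set on which $|\varrho|\ge1$. Assume that $h\ge2$, $B\ge1$ and
\begin{equation}\label{slabW}
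\int_{\{x\in[0,1]^n:\,|\phi(x)-\Lambda(x)|\le\delta\}}|\varrho(x)|\,dx\le B\delta^{1/h}
\end{equation}
for all affine $\Lambda$ and all $\delta\ge\la^{-1}$. Then, for every $\ve>0$,
\[
\|T_W\|_q\lesssim B\la^{-1/q+\ve}
\]
in each of the following cases:
\begin{itemize}
\item[(a)] $q=h+\frac{h-2}{2h-1}$;
\item[(b)] $h\ge5$ and $q=h+\frac1{h-2}$;
\item[(c)] $q=h\ge2d$.
\end{itemize}
\end{theorem}

This will be proved in Sections \ref{secsmall} and \ref{seclarge}. In the rest of this section we deduce Theorem \ref{main}. Let $q$ be as in (a), (b) or (c), and let $q<p<\infty$. Note that $p>2$.

\subsection{Reduction to a space-time estimate}

After a partition of unity and a rotation,
\[
A_tf(y)=\int f\big(y-t(x,\phi(x))\big)\rho(x)\,dx,\qquad\phi,\rho\in C_0^\infty(\RR^n),\ \rho\ge0.
\]
Where $|\xi_d|\ll|\xi|$, the function $\widehat\mu$ and its derivatives decay rapidly. We can therefore choose $\beta$ so that $(1-\sum_{\la\ge\la_0}\beta(\xi/\la))\widehat\mu(t\xi)$ is a Schwartz function, uniformly in $t\in[1,2]$, for any fixed $\la_0$. Thus
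\[
\M f\lesssim M_{\rm HL}f+\sum_{\la\ge\la_0}\Big(\sum_{k\in\mathbb Z}\ \sup_{2^k\le t\le2^{k+1}}|A_t\beta(2^kD/\la)f|^p\Big)^{1/p},
\]
where $M_{\rm HL}$ is the Hardy--Littlewood maximal operator. Also, $\sum_k\|\beta(2^kD/\la)f\|_p^p\lesssim\|f\|_p^p$ since $p\ge2$.

The function $t\mapsto A_tf_\la(y)$, $t\in\RR$, has spectrum in $[-C\la,C\la]$. It equals its convolution with $\la\varphi(\la\,\cdot)$ for a fixed Schwartz function $\varphi$. H\"older's inequality and the trivial bound $\|A_tf_\la\|_p\lesssim\|f\|_p$ then give
\[
\Big\|\sup_{1\le t\le2}|A_tf_\la|\Big\|_p\lesssim\la^{1/p}\|A_tf_\la\|_{L^p(\RR^d\times[\frac12,4])}+\la^{-1}\|f\|_p.
\]
By scaling, it now suffices to find $\eta>0$ such that
\begin{equation}\label{goal}
\|A_tf_\la\|_{L^p(\RR^d\times[\frac12,4])}\lesssim\la^{-1/p-\eta}\|f\|_p.
\end{equation}

Let $\sigma:=\la^{-\eta_0}$ with a small $\eta_0>0$. Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Put $\Sigma_\phi:=\sum_{i,j}(\partial_i\partial_j\phi)^2$, and split
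\[
\rho=\rho_0+\rho_1,\qquad\rho_0:=\rho\,\chi(\sigma^{-2}\Sigma_\phi).
\]

\subsection{The contribution by $\rho_1$}

We use the local smoothing theorem of Mockenhaupt--Seeger--Sogge \cite{MSS93} in the following form (compare \cite{Io94}). For $2<p<\infty$ there is $\eta_p>0$ such that
\[
\Big\|\int g\big(y-t(s,\gamma(s))\big)a(s)\,ds\Big\|_{L^p(\RR^2\times[\frac12,4])}\lesssim R^{-1/p-\eta_p}\|g\|_{L^p(\RR^2)}
\]
whenever $g$ has spectrum in $\{|\xi|\ge R\}$, $R\ge1$. This holds uniformly for $a$ in a bounded subset of $C_0^\infty([-1,1])$ and $\gamma$ in a small $C^\infty$-neighborhood of $s^2/2$.

Split $\rho_1$ smoothly into $O(\sigma^{-2n})$ pieces of diameter at most $\sigma^2$. On each piece, $|\partial_v^2\phi|\gtrsim\sigma$ for some unit vector $v$. We integrate first along the lines $x=x^0+\sigma^2sv$. Translation by $t(x^0,\phi(x^0))$ does not change the norm in \eqref{goal}. What remains is an average over a curve in the plane with basis
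\[
\sigma^2\big(v,\partial_v\phi(x^0)\big),\qquad\sigma^4\partial_v^2\phi(x^0)\,(0,1).
\]
In this basis the curve is $(s,\gamma(s))$, with $\gamma(s)=s^2/2+O(\sigma)$ in every $C^k$-norm, and the restrictions of $f_\la$ to parallel planes have spectrum in $\{|\xi|\gtrsim\sigma^5\la\}$. By Fubini's theorem, $\rho_1$ contributes $O(\sigma^{-C}\la^{-1/p-\eta_p})\|f\|_p$ to \eqref{goal}. We now fix $\eta_0<1/10$ with $C\eta_0<\eta_p$.

\subsection{The contribution by $\rho_0$}

Cover the support of $\rho$ by $O(\la^{n\ve})$ non-overlapping cubes $Q$ of side $\la^{-\ve}$. On each of them, approximate $\phi$ and $\rho$ by Taylor polynomials $\tilde\phi$ and $\tilde\rho$ of degree $O(1/\ve)$, with errors $O(\la^{-5})$ in $C^2(Q)$. If we replace $\phi$ by $\tilde\phi$ and $\rho_0$ by $\max\{\tilde\rho,0\}\chi(\sigma^{-2}\Sigma_{\tilde\phi})$, the operator in \eqref{goal} changes by $O(\la^{-1})$ in norm. On $Q$ the new density equals
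\[
\int_0^C\!\!\int_1^2|\chi'(s)|\,\mathbf 1_{W_{\tau,s}}\,ds\,d\tau,\qquad W_{\tau,s}:=\{x\in Q:\tilde\rho\ge\tau,\ \Sigma_{\tilde\phi}\le s\sigma^2\}.
\]
The range $\tau\le\la^{-1}$ contributes $O(\la^{-1})$.

For $\tau\ge\la^{-1}$ we translate $Q$ and dilate the first $n$ coordinates, so that $Q$ becomes the unit cube. The spectrum of $f_\la$ then still lies in a set where $\tilde\beta(\xi/\la)=1$, for a fixed $\tilde\beta$ of the same kind as $\beta$. By \eqref{slab}, the hypothesis \eqref{slabW} holds for the rescaled data, with $\varrho=\tilde\rho/\tau$ and $B=C\la^{n\ve}/\tau$. If $W$ denotes the rescaled set $W_{\tau,s}$, then
\[
\|T_W\|_q\lesssim B\la^{-1/q+\ve},\qquad\|T_W\|_\infty\lesssim|W|\lesssim B\sigma^{1/h}.
\]
The first bound is Theorem \ref{uniform}, and the second follows from Lemma \ref{sard} and \eqref{slabW}. We interpolate, integrate in $\tau$ and $s$, and sum over the cubes, whose volumes add up to $O(1)$. The contribution by $\rho_0$ to \eqref{goal} is then at most
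\[
C\big(\la^{-1/p+(n+2)\ve}\,\sigma^{(1-q/p)/h}+\la^{-1}\big)\|f\|_p.
\]
For sufficiently small $\ve$ this proves \eqref{goal}. Thus Theorem \ref{uniform} implies Theorem \ref{main}.

\section{Auxiliary results}

\subsection{Decoupling near a multiple root}

We recall the decoupling theorem of Bourgain--Demeter--Guth \cite{BDG}. The version for parallelepipeds is stated in \cite{GLYZ} at the exponent $m(m+1)$, and the form below follows by interpolation and H\"older's inequality.

\begin{theorem}\label{bdg}
Let $\gamma(\alpha)=(\alpha,\dots,\alpha^m)$ and $2\le q<\infty$. Split $[0,1]$ into $Z$ equal intervals $J$, and let $G_J$ have spectrum in
\[
\Big\{\gamma(\alpha)+\sum_{j=1}^mc_j\gamma^{(j)}(\alpha):\alpha\in J,\ |c_j|\lesssim Z^{-j}\Big\}.
\]
Then $\|\sum_JG_J\|_q^q\lesssim Z^{q-1-\min\{m(m+1)/2,\,q/2\}+\ve}\sum_J\|G_J\|_q^q$.
\end{theorem}

By Fubini's theorem, the same holds for functions on any $\RR^k$ whose spectra are mapped into these sets by one surjective linear map. The next lemma follows from this by the iteration of Pramanik--Seeger \cite{PS07}; see \cite{BGHS,KLO} for closely related statements.

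\begin{lemma}\label{root}
Let $M(u)$ be a square matrix of size $d+1$ whose entries are polynomials of degree $O(1)$. Let $m\ge1$, and let $K\ge1$ be dyadic. For $a\in[0,1]$ put
\[
\Omega_a:=\big\{\zeta:|M^{(m)}(a)\zeta|\gtrsim1,\ \ |M^{(k)}(a)\zeta|\lesssim\min\{1,K^{k-m}\}\text{ for all }k\ge0\big\}.
\]
Split $[0,1]$ into $K$ equal intervals $J$, and let $G_J$ have spectrum in the closure of $\bigcup_{a\in J}\Omega_a$. Then, for $2\le q<\infty$,
\[
\Big\|\sum_JG_J\Big\|_q^q\lesssim K^{q-1-\min\{m,q/2\}+\ve}\sum_J\|G_J\|_q^q.
\]
\end{lemma}

\begin{proof}
Let $Z\sim K^{\ve'}$ be dyadic, where $\ve'>0$ is small. We may assume that $Z$ is large. At the cost of a factor $Z^C$, with $C$ independent of $\ve'$, we keep only the $J$ in one dyadic interval $I_0$ of length $Z^{-m}$. At the same cost we localize $M^{(m)}(a_0)\zeta$ smoothly to a ball of radius $Z^{-m}$, where $a_0\in I_0$ is fixed. Then a suitable multiple $P_\zeta(u)$ of one component of $M(u)\zeta$ satisfies
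\[
P_\zeta^{(m)}=m!+O(Z^{-m})\ \text{ on }I_0,\qquad|P_\zeta^{(k)}(a)|\lesssim K^{k-m}\quad(k<m),
\]
for all remaining $\zeta\in\Omega_a$, $a\in I_0$.

Let $[b,b+s]\subset I_0$ be a dyadic interval with $s\ge Z/K$, and put $\tilde P_\zeta(v):=s^{-m}P_\zeta(b+sv)$. If $a=b+s\alpha$ with $0\le\alpha\le1$, Taylor's formula gives
\[
\tilde P_\zeta(v)=(v-\alpha)^m+\sum_{j=1}^mO(Z^{-j})(v-\alpha)^{m-j}+O(Z^{-m})
\]
in $C^m([0,1])$. Apply the linear map which takes a polynomial to its derivatives of orders $m-1,\dots,0$ at $v=0$, normalized so that $(v-\alpha)^m$ goes to $\gamma(\alpha)$. It takes $(v-\alpha)^{m-j}$ to a constant multiple of $\gamma^{(j)}(\alpha)$. These vectors form a basis with constant determinant, so the error term can be absorbed. The image of $\tilde P_\zeta$ therefore lies in the set described in Theorem \ref{bdg}.

This image depends linearly on $\zeta$. We may assume that the spectra are compact, and then perturb the linear map slightly to make it surjective. Thus we can decouple $[b,b+s]$ into $Z$ equal parts. We repeat this $O(1/\ve')$ times, and use H\"older's inequality once the intervals are shorter than $Z/K$. Since $m(m+1)/2\ge m$, the lemma follows if $\ve'$ is small enough.
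\end{proof}

\subsection{Averaging over one parameter}

\begin{proposition}\label{onepar}
Let $\|\cdot\|_u$, $u\in I$, be a polynomial family of norms. Let $2\le q<\infty$, $R>0$ and $0<\theta\le1$. Assume that $F_u\in L^q(\RR^{d+1})$ depends measurably on $u$ and has spectrum in $\{\zeta:\|\zeta\|_I\sim R,\ \|\zeta\|_u\lesssim\theta R\}$. Then
\[
\Big\|\int_IF_u\,du\Big\|_q\lesssim\theta^{1/q-\ve}L_q(I)^{1/q}\,|I|\,\sup_u\|F_u\|_q.
\]
\end{proposition}

\begin{proof}
By scaling we may assume that $I=[0,1]$, $R=1$ and $\sup_u\|F_u\|_q=1$. On the spectrum of $F_u$ we have $|M^{(k)}(u)\zeta|\lesssim1$ for all $k$. Decompose $F_u$ smoothly and dyadically according to the sizes of these vectors for $k\ge1$, collecting the sizes below $\theta$ in one term. This gives $O((\log\frac2\theta)^C)$ terms, and we treat one of them which is not identically zero.

Thus we may assume that there are numbers $\theta\le c_k\lesssim1$, independent of $u$ and with $c_0=\theta$, such that on the spectrum of $F_u$
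\[
|M^{(k)}(u)\zeta|\lesssim c_k,\qquad\text{and}\qquad|M^{(k)}(u)\zeta|\sim c_k\ \text{ if }c_k>\theta.
\]
Put $H(\ell):=\max_kc_k\ell^k$. Then $\log H$ is a convex, piecewise linear function of $\log\ell$. Hence there are points $1=\ell_0>\ell_1>\dots>\ell_r\gtrsim\theta$ and integers $m_1>\dots>m_r\ge1$ such that
\[
H(\ell)=c_{m_i}\ell^{m_i}\ \text{ on }[\ell_i,\ell_{i-1}],\qquad H(\ell_r)=\theta.
\]
Note that $c_{m_i}>\theta$. We round the $\ell_i$ to dyadic numbers, which affects only constants, and put $K_i:=\ell_{i-1}/\ell_i$.

Let $F_J:=\int_JF_u\,du$. On a dyadic interval $[b,b+\ell_{i-1}]$, apply Lemma \ref{root} to the $F_J$ with $|J|=\ell_i$, taking $m=m_i$, $K=K_i$ and the matrix $M(b+\ell_{i-1}v)/(c_m\ell_{i-1}^m)$. Its hypotheses hold because $c_k\ell^k\lesssim c_m\ell^m$ for both $\ell=\ell_i$ and $\ell=\ell_{i-1}$. We do this for $i=1,\dots,r$ and use $\sum_{|J|=\ell_r}\|F_J\|_q^q\le\ell_r^{q-1}$. The result is
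\[
\Big\|\int_0^1F_u\,du\Big\|_q^q\lesssim\theta^{-\ve}\prod_{i=1}^rK_i^{-\min\{m_i,q/2\}}.
\]

Let $\ell_*:=\ell_i$ for the largest $i$ with $m_i>q/2$, and let $\ell_*:=1$ if there is no such $i$. The product is comparable to $\ell_*^{q/2}\,\theta/H(\ell_*)$. Choose $\zeta$ in the spectrum of some $F_u$, and an interval $J\subset I$ of length $\ell_*$ containing $u$. By \eqref{qf} and the definition of the loss,
\[
H(\ell_*)\gtrsim\|\zeta\|_J\gtrsim\ell_*^{q/2}/L_q(I).
\]
So the product is $O(\theta L_q(I))$, as required.
\end{proof}

\section{Small $h$: Proof of Theorem \ref{uniform}(a)}\label{secsmall}

For $x\in W$ let $r(x)$ be the largest $s\in(0,1]$ such that
\[
|D^j\phi(x)|s^j\le\max\{\la^{-1},|D^2\phi(x)|s^2\}\qquad\text{for all }j\ge3,
\]
and let $\delta(x)$ be the value of the right-hand side at $s=r(x)$. Then $\la^{-1/3}\lesssim r(x)\le1$ and $\la^{-1}\le\delta(x)\lesssim1$. We split $W$ into the $O(\log^2\la)$ tame sets
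\[
V:=\{x\in W:r\le r(x)<2r,\ \delta\le\delta(x)<2\delta\},\qquad r,\delta\text{ dyadic}.
\]
On $V$ we have $|D^j\phi|\lesssim\delta r^{-j}$ for all $j\ge2$.

If a cube $Q\subset[0,1]^n$ meets $W$, then $|Q|\lesssim\int_Q|\varrho|$, since $\varrho$ is a polynomial of bounded degree. So \eqref{slabW} has the following consequence for $\delta'\ge\la^{-1}$:
\begin{itemize}
\item[$(*)$] Non-overlapping subcubes of $[0,1]^n$ which meet $W$ and lie in $\{|\phi-\Lambda|\le\delta'\}$ have total volume $O(B\delta'^{1/h})$.
\end{itemize}

\subsection{The $L^\infty$-bound}

We show that
\begin{equation}\label{infty}
\|T_V\|_\infty\lesssim|V|\lesssim B\delta^{\frac1h-\frac1{2h^2}}.
\end{equation}
First, for every cube $Q$ of side $s\le1$,
\begin{equation}\label{thin}
|V\cap Q|\lesssim(r/s)|Q|.
\end{equation}
This is trivial if $r=1$. Otherwise $r(x)<1$ on $V$, so at every $x\in V$ there is $j\ge3$ with $|D^j\phi(x)|\sim\delta r^{-j}$. Hence $V$ is covered by $O(1)$ sets $\{|g|\lesssim\delta r^{1-j},\ |\partial_ig|\gtrsim\delta r^{-j}\}$, where $g$ is a derivative of $\phi$ of order $j-1$. Such a set meets each line parallel to the $x_i$-axis in $O(1)$ intervals of length $O(r)$. This gives \eqref{thin}.

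If $r\le\delta^{1/h}$, then \eqref{thin} with $s=1$ proves \eqref{infty}. Otherwise $\delta<1$ and $r=\delta^\theta$ with $0\le\theta<1/h$. Choose a dyadic number $s\le1$ with $s\sim r^{1-2\theta}$. For $x\in V$ and $j\ge2$,
\[
|D^j\phi(x)|s^j\lesssim\big(|D^j\phi(x)|r^j\big)^{1-2\theta}\lesssim\delta^{1-2\theta}=\delta r^{-2}.
\]
Apply Lemma \ref{sard} with $\sigma=C\delta r^{-2}$, and then Taylor's formula. We find that each dyadic cube of side $s$ which meets $V$ lies in one of $O(1)$ sets $\{|\phi-\Lambda|\lesssim\delta r^{-2}\}$. By $(*)$ and \eqref{thin},
\[
|V|\lesssim\frac rs\,B(\delta r^{-2})^{1/h}\sim B\delta^{2\theta^2+(1-2\theta)/h}.
\]
The exponent is smallest at $\theta=1/(2h)$, and \eqref{infty} follows.

\subsection{The $L^2$-bound}

Next we show that
\begin{equation}\label{two}
\|T_V\|_2\lesssim B(\la\delta)^{-1/2}\delta^{1/h}.
\end{equation}
By the stationary set theorem of Basu--Guo--Zhang--Zorin-Kranich \cite{BGZZ}, every bounded, real-valued tame function $P$ on $[0,1]^n$ satisfies
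\[
\Big|\int_{[0,1]^n}e^{iP(x)}\,dx\Big|\lesssim\sup_{c\in\RR}|\{x\in[0,1]^n:|P(x)-c|\le1\}|.
\]
The same holds with $V$ in place of the cube: redefine $P(x):=Nx_1$ off $V$ and let $N\to\infty$. By Plancherel's theorem, it therefore suffices to bound the measure of
\[
V_\Lambda:=\{x\in V:|\phi(x)-\Lambda(x)|\le C\la^{-1}\}
\]
by the right-hand side of \eqref{two}, for every affine $\Lambda$.

Let $Q$ be a dyadic cube of side $r$ which meets $V_\Lambda$. Choose a dyadic $\gamma\ge1$ with $\gamma\delta\sim\delta+\sup_Q|\phi-\Lambda|$. We claim that
\begin{equation}\label{cube}
|V_\Lambda\cap Q|\lesssim\gamma^{-1}(\la\delta)^{-1/2}|Q|.
\end{equation}
On $Q$ we have $|D^2\phi|\lesssim\delta r^{-2}$. If $\gamma$ is large, some first derivative of $\phi-\Lambda$ must therefore have size $\gtrsim\gamma\delta/r$ throughout $Q$, and we even get the bound $(\gamma\la\delta)^{-1}|Q|$.

Now let $\gamma\lesssim1$. If $\la\delta\le1$, there is nothing to prove. Otherwise $|D^2\phi|\sim\delta r^{-2}$ on $V$. Then $V$ is covered by $O(1)$ sets $\{|\partial_v^2\phi|\gtrsim\delta r^{-2}\}$, with fixed unit vectors $v$. Each meets a line parallel to $v$ in $O(1)$ intervals. On each of these intervals the set $\{|\phi-\Lambda|\le C\la^{-1}\}$ has length $O(r(\la\delta)^{-1/2})$. This proves \eqref{cube}.

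By $(*)$, the cubes with a given $\gamma$ have total volume $O(B(\gamma\delta)^{1/h})$. Summing \eqref{cube} over $Q$ and $\gamma$, we obtain \eqref{two}.

\medskip
Interpolation between \eqref{infty} and \eqref{two} now gives
\[
\|T_V\|_q^q\lesssim B^q\la^{-1}\,\delta^{\frac2h-1+(q-2)\frac{2h-1}{2h^2}}.
\]
For $q=h+\frac{h-2}{2h-1}$ the exponent of $\delta$ is zero. Summing over the sets $V$ proves Theorem \ref{uniform}(a). \qed

\section{Large $h$: Proof of Theorem \ref{uniform}(b) and (c)}\label{seclarge}

In this section $A\lessapprox A'$ means $A\lesssim\la^{C\ve}A'$, with $C$ depending only on $d$ and $q$. For $\zeta=(\xi,\tau)\in\RR^{d+1}$ and non-empty $V\subset[0,1]^n$ put
\[
P_\zeta(x):=\tau+\xi\cdot(x,\phi(x)),\qquad\|\zeta\|_V:=\max\Big\{\sup_{x\in V}|P_\zeta(x)|,\ \la^{-1}|\zeta|\Big\}.
\]
Let $\psi$ be a Schwartz function with spectrum in $[-1,1]$ and with $|\psi|\ge1$ on $[\frac12,4]$. Let $\|f\|_q=1$, and define
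\[
F_x(y,t):=\psi(t)f_\la\big(y-t(x,\phi(x))\big).
\]
Then $\|F_x\|_{L^q(\RR^{d+1})}\lesssim1$, and on the spectrum of $F_x$ we have
\begin{equation}\label{spec}
\|\zeta\|_{\{x\}}\lesssim1,\qquad|\zeta|\sim|\xi_d|\sim\la.
\end{equation}
We have to prove that $\|\int_WF_x\,dx\|_q\lessapprox B\la^{-1/q}$.

\subsection{Decomposition into cells}

For $a\in\RR^i$, $0\le i\le n$, let $V_a:=\{x\in V:(x_1,\dots,x_i)=a\}$. For $i=0$ this means $V$ itself. We call a tame set $V$ a {\it cell} with parameters $b_1,\dots,b_n$ and $L_1,\dots,L_n$ if the following holds for every $1\le i\le n$ and every $a\in\RR^{i-1}$ with $V_a\ne\emptyset$:
\begin{itemize}
\item[] The set $I_a:=\{u:V_{(a,u)}\ne\emptyset\}$ is an interval of length $\sim b_i$. The family of norms $u\mapsto\|\cdot\|_{V_{(a,u)}}$ is regular on $I_a$, and $L_q(I_a)\sim L_i$.
\end{itemize}
Note that then $|V|\sim b_1\cdots b_n$, and that $\sup_{u\in I_a}\|\cdot\|_{V_{(a,u)}}=\|\cdot\|_{V_a}$.

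\begin{lemma}\label{cells}
Up to a set of measure $\lessapprox\la^{-1}$, the set $W$ is a disjoint union of $\lessapprox1$ cells.
\end{lemma}

\begin{proof}
We arrange the condition for $i=n,n-1,\dots,1$, in this order. Let $V$ be one of the tame pieces present before step $i$. Apply Lemma \ref{partition} to its projection $E\subset\RR^{i-1}\times[0,1]$ and to the norms $\|\cdot\|_{V_{(a,u)}}$, which form a tame family by (T1).

For each $E^\nu$, the length of the fiber over $a$ lies in $[\la^{-2},1]$, and its loss lies in $[1,C\la]$. We split $E^\nu$ further according to the dyadic sizes of these two quantities. To do this tamely also for irrational $q$, note that by \eqref{qf} the loss is comparable to the maximum of the $O(\log\la)$ tame functions
\[
a\mapsto2^{-jq/2}\sup_{|J|=2^{-j}|I_a|}\ \sup_{\zeta\ne0}\frac{\|\zeta\|_{I_a}}{\|\zeta\|_J},\qquad1\le2^j\lesssim\la.
\]
Compare these functions, and the length, with all dyadic numbers in the relevant ranges. This involves $O(\log^2\la)$ polynomials in $a$ of degree $O(1)$. Their sign conditions divide $\RR^{i-1}$ into $O((\log\la)^C)$ tame sets, for instance the cells of a cylindrical decomposition, each of which is described by $O(1)$ polynomials of degree $O(1)$. On each of them both quantities are constant up to bounded factors.

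Replace $V$ by its parts lying over the resulting subsets of $E$. This multiplies the number of pieces by $O(\la^{3\ve})$ and discards measure $O(\la^{-1})$ from $V$. The later steps keep or remove entire slices $V_a$, $a\in\RR^{i-1}$, so they preserve what has been achieved.
\end{proof}

The discarded set contributes $\lessapprox\la^{-1}$ by Minkowski's inequality. From now on we fix a cell $V$.

\subsection{The estimate for a cell}

\begin{lemma}\label{cellest}
We have
\[
\Big\|\int_VF_x\,dx\Big\|_q^q\lessapprox\la^{-1}B^h\,|V|^{q-h}\,L_1\cdots L_n.
\]
\end{lemma}

\begin{proof}
For $a\in\RR^i$ with $V_a\ne\emptyset$, let $G_a$ be the integral of $F_x$ over $V_a$ with respect to $dx_{i+1}\cdots dx_n$. Choose matrices $M_a$, tame in $a$, with $|M_a\zeta|\sim\|\zeta\|_{V_a}$. Let $1=\sum_{R\ge1}\Pi_{a,R}$ be a smooth dyadic partition of unity in the variable $M_a\zeta$, regarded as a sum of Fourier multipliers. Thus $\Pi_{a,R}$ localizes to $\|\zeta\|_{V_a}\sim R$ if $R>1$, and to $\|\zeta\|_{V_a}\lesssim1$ if $R=1$. By \eqref{spec}, only $R\lesssim\la$ will occur. We claim that
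\begin{equation}\label{induct}
\|\Pi_{a,R}G_a\|_q\lessapprox R^{-1/q}\prod_{j>i}b_jL_j^{1/q},\qquad a\in\RR^i.
\end{equation}

For $i=n$ we have $G_x=F_x$, and the claim follows from \eqref{spec}. Assume it for some $i\ge1$, and let $a\in\RR^{i-1}$. Since $\|\cdot\|_{V_{(a,u)}}\le\|\cdot\|_{V_a}$,
\[
\Pi_{a,R}G_a=\sum_{R'\lesssim R}\int_{I_a}\Pi_{a,R}\,\Pi_{(a,u),R'}\,G_{(a,u)}\,du.
\]
For $R=1$ we use Minkowski's inequality. For $R>1$ we apply Proposition \ref{onepar} with $\theta=\min\{1,R'/R\}$. In both cases each of the $O(\log\la)$ terms has norm
\[
\lessapprox(R'/R)^{1/q}\,b_iL_i^{1/q}\cdot R'^{-1/q}\prod_{j>i}b_jL_j^{1/q}.
\]
This proves \eqref{induct} by downward induction.

Now take $i=0$, so that $G_a=\int_VF_x\,dx$. If $\Pi_{a,R}G_a\ne0$, there is $\zeta$ with $|\xi_d|\sim\la$ and $\sup_V|P_\zeta|\lesssim R$. Dividing by $\xi_d$, we see that $V\subset\{|\phi-\Lambda|\lesssim R/\la\}$ for an affine $\Lambda$. By \eqref{slabW}, $|V|\lesssim B(R/\la)^{1/h}$, that is, $R\gtrsim\la(|V|/B)^h$. Summing \eqref{induct} over these $R$ proves the lemma.
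\end{proof}

\subsection{The total loss}

\begin{lemma}\label{total}
If $q\ge5$, then $L_1\cdots L_n\lesssim|V|^{-1/(q-2)}$.
\end{lemma}

\begin{proof}
Let $X:=\{\zeta:\xi_d=0\}$. The functions $P_\zeta$ with $\zeta\in X$ are exactly the affine functions on $\RR^n$. For non-empty $U\subset[0,1]^n$, let $\Delta(U)$ be the reciprocal of the volume of $\{\zeta\in X:\|\zeta\|_U\le1\}$. Then
\begin{equation}\label{ends}
\Delta(V)\lesssim1,\qquad\Delta(\{x\})\sim\la^{-n}.
\end{equation}

Let $a\in\RR^{i-1}$ with $V_a\ne\emptyset$. Take $J\subset I_a$ as in Lemma \ref{volume}(b), and let $u\in J$. The affine function $x_i-u$ corresponds to a vector $\zeta\in X$ with
\[
\|\zeta\|_{V_{(a,u)}}\lesssim\la^{-1},\qquad\|\zeta\|_J\gtrsim|J|.
\]
The unit ball of $\|\cdot\|_J$ is contained in that of $\|\cdot\|_{V_{(a,u)}}$. For two nested symmetric convex bodies, the ratio of the volumes is at least a constant times the ratio of the radii in any one direction. Hence $\Delta_J\gtrsim\la|J|\,\Delta(V_{(a,u)})$, and Lemma \ref{volume}(b) gives
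\[
\Delta(V_a)\gtrsim\la b_iL_i^{q-2}\,\Delta(V_{(a,u)}).
\]
Apply this for $i=1,\dots,n$, each time passing from $a$ to $(a,u)$. We end at a single point, and \eqref{ends} yields
\[
1\gtrsim\prod_{i=1}^nb_iL_i^{q-2}\sim|V|\,(L_1\cdots L_n)^{q-2}.\qedhere
\]
\end{proof}

In case (b) of Theorem \ref{uniform} we have $q\ge5$ and $q-h=\frac1{h-2}\ge\frac1{q-2}$. Lemma \ref{total} then shows that $|V|^{q-h}L_1\cdots L_n\lesssim1$. In case (c) the same bound holds by Lemma \ref{volume}(a). Since $B\ge1$ and $q\ge h$, Lemma \ref{cellest} gives
\[
\Big\|\int_VF_x\,dx\Big\|_q\lessapprox B\la^{-1/q}
\]
in both cases. We sum over the cells of Lemma \ref{cells} and recall that $\ve$ was arbitrary. This completes the proof of Theorem \ref{uniform}, and hence of Theorem \ref{main}. \qed

\end{document}
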